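\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[centering,text={15.5cm,22cm}]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bZ}{\mathbb Z}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bR}{\mathbb R}
\newcommand{\bC}{\mathbb C}
\newcommand{\bP}{\mathbb P}
\newcommand{\bV}{\mathbb V}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\cX}{\mathcal X}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\tN}{\tilde N}
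\newcommand{\tS}{\tilde S}
\newcommand{\tX}{\tilde X}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\divi}{div}

\title{Looijenga's conjecture in arbitrary characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a cusp singularity over an algebraically closed field of any
characteristic is smoothable, in equal or in mixed characteristic, if and only
if its dual cycle is an anticanonical divisor on a rational surface. We also
prove that every smoothing of a cycle of planes has the numerical type of a
Looijenga pair. This is a numerical converse to the mirror construction of
Gross, Hacking and Keel.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Throughout, $k$ is an algebraically closed field of arbitrary characteristic.
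We write $R$ for a complete discrete valuation ring with residue field $k$ and
uniformizer $t$. It may have mixed characteristic.

\begin{definition}
Let $D=D_1+\cdots+D_n$ be a cycle of rational curves on a smooth surface (for
$n=1$, a rational curve with one node). Its \emph{type} is the sequence
$d=(d_1,\dots,d_n)$, where $d_i=-D_i^2$ if $n\ge2$ and $d_1=2-D^2$ if $n=1$.
A \emph{Looijenga pair} $(Y,D)$ consists of a smooth projective rational
surface $Y$ and such a cycle $D\in|-K_Y|$. A sequence of integers is
\emph{anticanonical} if it is the type of a Looijenga pair.
\end{definition}

Whether a sequence is anticanonical does not depend on $k$, see
Proposition~\ref{qp}.

\begin{definition}
By a \emph{singularity} we mean the spectrum $X$ of a complete local
$k$-algebra of dimension two with residue field $k$.
\begin{enumerate}
\item A normal singularity is \emph{simple elliptic of degree $e$} if the
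exceptional locus of its minimal resolution is an elliptic curve of square
$-e$. It is a \emph{cusp} if this locus is a cycle of rational curves.
\item The type of the cycle of a cusp can be written
\[
(r_1+3,2^{s_1},\dots,r_l+3,2^{s_l}),\qquad r_j,s_j\ge0,
\]
where $2^s$ denotes $s$ entries equal to $2$. The \emph{dual type} is
$(2^{r_1},s_1+3,\dots,2^{r_l},s_l+3)$.
\item A \emph{deformation} of $X$ over $R$ is $\cX=\Spec\cA$, where $\cA$ is a
complete local flat $R$-algebra with $\Spec\cA/t=X$. It is a \emph{smoothing}
if the Jacobian ideal of $\cA$ over $R$ contains a power of $t$. In that case
$\cA[1/t]$ is regular.
\end{enumerate}
\end{definition}

Looijenga \cite{L81} showed that the dual type of a smoothable complex cusp is
anticanonical, and conjectured the converse. Friedman and Miranda \cite{FM83}
treated short cycles. The conjecture was proved by Gross, Hacking and Keel
\cite{GHKI}, and again by Engel \cite{E18}. The Torelli theorem for Looijenga
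pairs \cite{GHK} has since been used to study the smoothing components
\cite{EF21}, which Park and Shin have now classified \cite{PS26}.

All of this work is over $\bC$, for a definite reason. The Looijenga pair
attached to a smoothing is found by deforming an Inoue surface which contains
the cusp, and that surface is not algebraic. Cusps occur in every
characteristic, for instance on Hilbert modular surfaces and on stable limits
of surfaces. Their Frobenius liftability is proved in \cite{KT26}, but we know
of no earlier criterion for smoothing them in characteristic $p$. Our main
result is the following.

\begin{theorem}[Looijenga's conjecture]\label{main}
For a cusp $X$ over $k$ the following are equivalent.
\begin{enumerate}
\item $X$ has a smoothing over $k[[t]]$.
\item $X$ has a smoothing over some $R$, of equal or mixed characteristic.
\item The dual type of $X$ is anticanonical.
\end{enumerate}
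\end{theorem}

No prime is excluded. The proof of (2)$\Rightarrow$(3) is algebraic. It uses
neither Inoue surfaces nor semistable reduction, and over $\bC$ it gives a new
proof of Looijenga's theorem. The proof of (3)$\Rightarrow$(1) also shows that
smoothing components behave well under reduction.

\begin{theorem}\label{reduction}
Let $X$ be a cusp or simple elliptic singularity in characteristic $p$. Let $V$
be the base of its versal deformation over the Witt vectors $W(k)$, and
$V^\circ\subset V$ the locus of smooth fibres. Then every irreducible
component of the reduction modulo $p$ of $\overline{V^\circ}$ meets $V^\circ$.
\end{theorem}

Since we do not compactify, the method applies to non-isolated singularities.
The basic one is the central fibre of the mirror families of \cite{GHKI}.

\begin{definition}\label{vertexdef}
For $n\ge3$, the \emph{vertex} $\bV_n\subset\Spec k[[x_1,\dots,x_n]]$ is the
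union of the coordinate planes $\Pi_{i,i+1}$, $i\in\bZ/n$. Let $\cX$ be a
smoothing of $\bV_n$ and $\eta_i$ the generic point of the $x_i$-axis. There
are lifts $u,v\in\cO_{\cX,\eta_i}$ of $x_{i-1},x_{i+1}$ such that
\begin{equation}\label{axis}
uv=t^{c_i}w,\qquad c_i\ge1,\quad w\in\cO_{\cX,\eta_i}^\times .
\end{equation}
Let $d_i$ be the order at the origin of the restriction of $w$ to the axis. We
say that the smoothing has \emph{type} $(d_1,\dots,d_n)$.
\end{definition}

To find $u$ and $v$, start with any lifts and write $uv=t^jw$. If $w$ is not a
unit then $w\equiv uw_1+vw_2 \bmod t$, and passing to $u-t^jw_2$, $v-t^jw_1$
increases $j$. The process stops because $\cX$ is normal and excellent.

\begin{theorem}\label{vertex}
The type of any smoothing of $\bV_n$ over any $R$ is anticanonical. If
$\operatorname{char}k=0$, the types of smoothings of $\bV_n$ are exactly the
anticanonical sequences of length $n$.
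\end{theorem}

There is no definiteness hypothesis here. The existence half of
Theorem~\ref{vertex} is due to \cite{GHKI}. The other half says that mirror
families already account for all numerical types of smoothings of the vertex.
As far as we know it is new over $\bC$ as well.

\begin{remark}
Three limits of these results should be noted. The implication
(3)$\Rightarrow$(1) of Theorem~\ref{main} is deduced from the complex case,
which we do not reprove. We do not extend the classification of \cite{PS26} to
characteristic $p$. Finally, we do not claim that every smoothing of $\bV_n$
is itself a mirror family.
\end{remark}

The proofs go as follows. In \S\ref{dlt} we replace a smoothing by a dlt model,
using a theorem of Koll\'ar which holds in all characteristics. The special
fibre need not be reduced, and its multiplicities may be divisible by $p$. Its
dual complex is nevertheless an integral affine sphere or disc. We show in
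\S\ref{necessity} that the singular points coming from complete components are
those of \emph{complex} Looijenga pairs. For this we lift each component
separately to characteristic zero, using the period point of \cite{GHK}, and
only then take a cyclic cover. The resulting relation in the braid group is
turned into a Looijenga pair by a theorem of Orevkov. In \S\ref{sufficiency} we
apply this necessary condition, in mixed characteristic, to the singularities
of nearby fibres. Sufficiency then follows by induction.

Several ingredients are borrowed. Dual complexes of semistable models of cusp
smoothings appear in \cite{FM83}, and their affine structure in \cite{E18}. For
affine structures coming from non-reduced models see \cite{NXY19}. Lifting the
monodromy to the braid group is the device behind the Gauss--Bonnet theorem of
\cite{KS06}. For the relation between factorizations and Looijenga pairs
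compare \cite{A15}.

\section{Looijenga pairs and braids}\label{braids}

A \emph{toric blowup} of a Looijenga pair is a sequence of blowups of nodes of
the boundary, the new boundary being the reduced total transform. An
\emph{interior blowup} is the blowup of a smooth point of the boundary, the new
boundary being the strict transform. After a toric blowup, any Looijenga pair
is obtained from a toric pair by interior blowups \cite[Lemma~1.3]{GHK}. The
proof uses only the classification of rational surfaces, and is valid over $k$.

Let $B_3$ be the braid group, with generators $\sigma_1,\sigma_2$, and put
$\Delta=\sigma_1\sigma_2\sigma_1$. Then $\Delta\sigma_1\Delta^{-1}=\sigma_2$
and $\Delta^2$ is central. A braid is \emph{quasipositive} if it is a product
of conjugates of $\sigma_1$. For a sequence of integers $d$ set
\[
\rho(d)=\Delta^4\,(\Delta^{-1}\sigma_1^{d_1})\cdots(\Delta^{-1}\sigma_1^{d_n}).
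\]

We identify $B_3$ with the preimage of $\SL_2(\bZ)$ in the universal cover of
$\SL_2(\bR)$. The generators are the lifts of
$\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ and
$\left(\begin{smallmatrix}1&0\\-1&1\end{smallmatrix}\right)$ along unipotent
one-parameter subgroups \cite[\S10]{M71}. Thus $\Delta^{-1}$ is the rotation
through $\pi/2$. The element $\Delta^{-1}\sigma_1^{d}$ is the lift of
$\left(\begin{smallmatrix}0&-1\\1&d\end{smallmatrix}\right)$ which turns the
first basis vector through $\pi/2$.

By an \emph{integral affine structure} on a surface we mean an affine structure
with a parallel lattice in the tangent bundle. Suppose the surface is oriented.
Let $\gamma$ be a loop with linear monodromy $M$, and $\xi$ a nowhere zero
vector field along $\gamma$. Developing turns $\xi$ into a path in
$\bR^2\setminus0$ from a vector to its image under $M$. This path determines a
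lift $h(\gamma,\xi)\in B_3$ of $M$. The following properties are immediate.
\begin{enumerate}
\item[(a)] If $\xi$ is defined on the whole surface, $h(\,\cdot\,,\xi)$ is a
homomorphism on the fundamental group.
\item[(b)] Adding a counterclockwise turn to $\xi$ multiplies $h$ by
$\Delta^{-4}$.
\item[(c)] Let $(e_0,e_1)$ be an oriented lattice basis. Suppose
$e_{i-1}+e_{i+1}=d_ie_i$ and $M(e_0,e_1)=(e_n,e_{n+1})$. If $\xi$ develops to a
path through $e_0,\dots,e_n$, turning counterclockwise by less than $\pi$ at
each step, then $h(\gamma,\xi)=\Delta^{-4}\rho(d)$.
\end{enumerate}

A cycle $D\subset Y$ of type $d$ has an \emph{affine cone} $B(Y,D)$
\cite[\S1]{GHKI}. It is glued from standard quadrants
$\langle e_i,e_{i+1}\rangle$ by the relations $e_{i-1}+e_{i+1}=d_ie_i$, and is
unchanged by toric blowups. Property (c) applies to the radial field around its
origin.

\begin{proposition}\label{qp}
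A sequence $d$ is anticanonical if and only if $\rho(d)$ is quasipositive.
\end{proposition}

\begin{proof}
We have $\sigma_1\Delta^{-1}\sigma_1\Delta^{-1}\sigma_1=\Delta^{-1}$. So the
conjugacy class of $\rho(d)$ is unchanged by the operation on sequences
corresponding to the blowup of a node. Increasing one $d_i$ by $1$ multiplies
$\rho(d)$ by a conjugate of $\sigma_1$. Also $\rho(d)=1$ if and only if the
vectors $e_i$ in (c) close up after exactly one turn, that is, if and only if
$d$ is the type of a toric pair. The existence of toric models now gives the
``only if'' direction.

For the converse, blow up nodes until $n\ge4$ and all $d_i\ge0$. Then
\[
\rho(d)=\sigma_2^{d_1}\sigma_1^{d_2}\sigma_2^{d_3}\cdots\;\Delta^{-(n-4)} .
\]
We use the following theorem of Orevkov \cite{O04}, \cite[Corollary~1]{O15}.
Let $W$ be a positive word in $\sigma_1,\sigma_2$, let $r\ge0$, and suppose
$W\Delta^{-r}$ is quasipositive. Then one can delete letters of $W$ so that the
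remaining word equals $\Delta^r$.

This gives integers $0\le d_i'\le d_i$ with $\rho(d')=1$. Take the toric pair
of type $d'$ over $k$, and perform $d_i-d_i'$ interior blowups on its $i$th
boundary component. Finally contract the boundary curves introduced at the
start.
\end{proof}

\begin{lemma}\label{dual}
Let $d'$ be the type of a cusp. Then $\Delta^8\rho(d')^{-1}$ is conjugate to
$\rho(d)$, where $d$ is the dual type read backwards.
\end{lemma}

\begin{proof}
Since
$\Delta^{-1}\sigma_1^{j}=\sigma_1^{-1}(\sigma_2^{-1}\sigma_1^{j-2})\sigma_1$,
the braid $\Delta^{-4}\rho(d')$ is conjugate to
$\prod_i\sigma_2^{-1}\sigma_1^{d_i'-2}$. This is a cyclic word in the two
letters $\sigma_1$ and $\sigma_2^{-1}$. Passing to the dual type exchanges the
letters. Inverting and conjugating by $\Delta$ exchanges the letters and
reverses the word.
\end{proof}

Call a singular point of an integral affine surface a \emph{Looijenga point} if
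it is locally isomorphic to the origin of the affine cone of a Looijenga pair.

\begin{proposition}\label{disc}
Let $P$ be an oriented closed disc with an integral affine structure away from
finitely many interior Looijenga points. Let $\xi$ be a nowhere zero field
along $\partial P$ which is tangent or transverse to $\partial P$. Then
$\Delta^4h(\partial P,\xi)$ is quasipositive.
\end{proposition}

\begin{proof}
Remove small discs around the singular points. Embed what is left in the plane,
and let $\xi_0$ be a constant vector field. Along $\partial P$ the field $\xi$
makes one counterclockwise turn relative to $\xi_0$. The same is true of the
radial field along a small counterclockwise loop $\gamma$ around a singular
point. By (b), $h(\partial P,\xi_0)=\Delta^4h(\partial P,\xi)$. By (b), (c) and
Proposition~\ref{qp}, each $h(\gamma,\xi_0)$ is quasipositive. Now apply (a).
\end{proof}

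We next show how Looijenga points survive a change of lattice. An
\emph{internal $(-2)$-curve} is a smooth rational curve of square $-2$ which
does not meet the boundary.

\begin{lemma}\label{liftpair}
Let $(Y,D)$ be a Looijenga pair over $k$, with internal $(-2)$-curves
$G_1,\dots,G_s$. There is a complex Looijenga pair with the same Picard lattice
and boundary classes, on which the classes of the $G_l$ are again represented
by internal $(-2)$-curves.
\end{lemma}

\begin{proof}
By the Lefschetz principle we may assume that $k$ has characteristic $p$, and
it suffices to lift to $W(k)$. Toric blowups can be undone in families, so we
may assume that $(Y,D)$ is obtained from a toric pair by interior blowups.
Write the centres as $-a_{ij}\in k^\times$, in the toric coordinate on the
$i$th boundary component. Perform the same blowups over $W(k)$ along the
sections $-[a_{ij}]$, where brackets denote Teichm\"uller lifts. This gives a
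lift of $Y$ with relative boundary $\cD$ and the same Picard lattice.

A line bundle $L$ on the toric surface restricts on the boundary to the divisor
which has multiplicity $L\cdot D_i$ at the point $-1$ of $D_i$. This is
\cite[Lemma~2.8]{GHK}, whose proof works over $\bZ$. So if a class is
orthogonal to all $D_i$, its period in $\Pic^0(D)=\Gm$ is a monomial in the
$a_{ij}$. The period of the lifted class is the same monomial in the
$[a_{ij}]$.

The curve $G=G_l$ has period $1$. Hence the lift $\cL$ of $\cO(G)$ is trivial
on $\cD$. The cohomology of $\cO(G-D)$ is Serre dual to that of $\cO(-G)$,
which vanishes in all degrees. Therefore $H^0(\cL)\to H^0(\cO_\cD)$ is an
isomorphism. The section corresponding to $1$ cuts out a lift of $G$ disjoint
from $\cD$.
\end{proof}

\begin{lemma}\label{cover}
Let $(Y,D)$ be a Looijenga pair over $k$ with $n\ge2$. Let $m\ge1$ and
$m_1,\dots,m_n$ be integers with $\gcd(m,m_j,m_{j+1})=1$ for all $j$. Suppose
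\[
\sum m_jD_j+\sum b_lG_l\in m\Pic Y,
\]
where $b_l\in\bZ$ and the $G_l$ form a negative definite configuration of
internal $(-2)$-curves. Replace the lattice of $B(Y,D)$ by the sublattice given
on $\langle e_j,e_{j+1}\rangle$ by
\[
\{\alpha e_j+\beta e_{j+1}\mid \alpha m_j+\beta m_{j+1}\equiv0 \bmod m\}.
\]
Then the origin is still a Looijenga point.
\end{lemma}

\begin{proof}
By Lemma~\ref{liftpair} we may assume $k=\bC$. Contract the $G_l$, to get a
surface $S$ with rational double points. There is a rational function $f$ on
$S$ with $\divi f\equiv\sum m_jD_j$ modulo $m$. Let $\pi\colon S'\to S$ be the
normalized cover given by $f^{1/m}$, and $D'$ the reduced preimage of $D$.

Near a node of $D$ the cover is the normalization of $z^m=x^{m_j}y^{m_{j+1}}$.
By the gcd condition this is a single toric germ, and its cocharacter lattice
is the sublattice in the statement. In particular $S'$ is irreducible and $D'$
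is a cycle. Outside $D$ the cover is \'etale in codimension one. So
$K_{S'}+D'\sim0$, and $S'\setminus D'$ has only rational double points. Resolve
these minimally, and resolve the toric singularities torically. We obtain a
Looijenga pair whose affine cone has the same cones as $B(Y,D)$, suitably
subdivided, with the new lattice.

It remains to compare the affine structures across the rays. A function
$\varphi$ which is linear on each cone is linear across the $j$th ray exactly
when $\sum\varphi(e_i)D_i$ has degree zero on $D_j$. By the projection formula
this condition is preserved by pullback.
\end{proof}

\section{Dlt models of a smoothing}\label{dlt}

We use the terminology of \cite{K13}. Recall that a dlt pair is simple normal
crossing (snc) at the generic point of each log canonical centre. The following
is \cite[Theorems~2 and~9]{K21}, which extends work of Hacon and Witaszek
\cite{HW22}, applied to a log resolution provided by \cite{CP19}, \cite{KW21}.
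It holds in every residue characteristic.

\begin{theorem}[Koll\'ar]\label{kollar}
Let $\cX$ be the spectrum of a normal complete local ring of dimension three,
and $X$ a reduced divisor with $K_\cX+X$ Cartier. There is a projective
birational morphism $g\colon\cZ\to\cX$ from a normal scheme with the following
properties.
\begin{enumerate}
\item The exceptional locus is a divisor whose components are $\bQ$-Cartier.
\item If $\Theta$ is the sum of these components and the strict transform of
$X$, then $(\cZ,\Theta)$ is dlt and $K_\cZ+\Theta$ is $g$-nef.
\end{enumerate}
\end{theorem}

We also need two standard facts.
\begin{enumerate}
\item[(F1)] If $\cA$ is a complete local domain of dimension three and $f$ is a
nonunit, the punctured spectrum of $\cA/f$ is connected \cite[XIII, 2.1]{SGA2}.
\item[(F2)] Let $(S,D)$ be a canonical surface pair with $D$ reduced. At a
point of $D$ both $S$ and $D$ are regular, and elsewhere $S$ has at worst
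rational double points \cite[2.29]{K13}.
\end{enumerate}

The normal Gorenstein log canonical singularities are smooth points, rational
double points, simple elliptic singularities and cusps \cite[\S3.3]{K13}.

\begin{lemma}\label{lc}
Let $\cX$ be a deformation of a normal Gorenstein log canonical singularity
$X$, or a smoothing of $X=\bV_n$. Then $K_\cZ+\Theta=g^*(K_\cX+X)\sim0$. In
particular $(\cX,X)$ is log canonical.
\end{lemma}

\begin{proof}
The scheme $\cX$ is normal and Gorenstein. Write
$K_\cZ+\Theta+F=g^*(K_\cX+X)$, with $F$ exceptional. By the negativity lemma
$F\ge0$, and if $F\ne0$ its support contains the closed fibre of $g$. As $F$ is
$\bQ$-Cartier, it then meets the strict transform $Z$ of a component of $X$
along a curve.

This curve lies on two components of $\Theta$. So it has coefficient greater
than $1$ in the different of $\Theta-Z+F$ on the normalization of $Z$. This is
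impossible, since the normalization of $X$ with its conductor is log canonical.
\end{proof}

For the rest of this section $\cX$ is a smoothing of a cusp, of a simple
elliptic singularity, or of $\bV_n$. In the last case we assume that all
$c_i\ge2$. This can be arranged by a ramified base change, which preserves the
type.

Every exceptional divisor has discrepancy $-1$, so it lies over the origin $0$
or over an axis of $\bV_n$. Write
\[
\Theta=\sum Z_a,\qquad \divi t=\sum m_aZ_a .
\]
Then $m_a=1$ for the strict transforms of the components of $X$. Let $S_a$ be
the normalization of $Z_a$. Let $D_a\subset S_a$ be the reduced preimage of the
\emph{double curves}, that is, of the curves lying on a second component. A
\emph{triple point} is a point where $\Theta$ is snc with three components.

\begin{lemma}\label{structure}
\begin{enumerate}
\item Each $Z_a$ is $\bQ$-Cartier, and $(\cZ,\Theta)$ is snc at all points of
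codimension two. The map $S_a\to Z_a$ is bijective.
\item We have $K_{S_a}+D_a\sim0$. The surface $S_a$ is regular along $D_a$ and
has at worst rational double points elsewhere. The divisor $D_a$ is snc, and
its nodes are the triple points on $Z_a$.
\item Let $C\subset Z_a\cap Z_b$ be a complete double curve. Then $Z_b\cdot C$
is the self-intersection of $C$ on $S_a$. The remaining components of $\Theta$
meet $C$ only at triple points.
\end{enumerate}
\end{lemma}

\begin{proof}
The discrepancies of $(\cZ,\Theta)$ are integers. So at any point which is not
a log canonical centre, all divisors centred there have discrepancy at least
$0$. By (F2), the pair is snc in codimension two.

The exceptional components and $\divi t$ are $\bQ$-Cartier, hence so is the
strict transform of $X$. Suppose $X=\bV_n$ and two of the planes meet in $\cZ$.
By (F1), two of them meet along a curve. Since $\cX$ is singular along the
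axes, this curve lies in the exceptional locus of $g$. It then lies on three
components of $\Theta$, a contradiction. So the planes are disjoint in $\cZ$,
and each is $\bQ$-Cartier.

Each $Z_a$ is regular in codimension one. By (F1) it is therefore unibranch,
which completes (1).

By (1) the different on $S_a$ is $D_a$. By adjunction \cite[4.8]{K13}, the pair
$(S_a,D_a)$ is canonical at closed points other than triple points. Now (2)
follows from (F2).

For (3), a component $Z_l\ne Z_a$ pulls back to the sum of those components of
$D_a$ which lie on $Z_l$. These are disjoint, by (2).
\end{proof}

By adjunction, a complete component of $D_a$ is either an elliptic curve with
no triple points, or a rational curve with exactly two.

\begin{lemma}\label{components}
\begin{enumerate}
\item Suppose $S_a$ is complete, with minimal resolution $\tS_a$. If $D_a$ has
a node then $(\tS_a,D_a)$ is a Looijenga pair. Otherwise, either $D_a$ is one
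elliptic curve, of square at most $9$, or it is a union of two elliptic curves
$C,C'$ with $C^2+C'^2\le0$.
\item If $Z_a$ is the strict transform of a normal $X$, or of a plane in
$\bV_n$, then $S_a$ is obtained from the minimal resolution of $X$, or from the
plane, by blowing up nodes of the boundary. The boundary is the exceptional
curve in the first case, and the pair of axes in the second.
\item The components over the $i$th axis form a chain joining $\Pi_{i-1,i}$ to
$\Pi_{i,i+1}$. Each is a $\bP^1$-fibration over $\Spec k[[x_i]]$. Its boundary
$D_a$ is a chain whose two ends are sections and whose other members lie in the
closed fibre.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The divisor $D_a$ is nonzero and anticanonical. So $\tS_a$ is birationally
ruled over a curve of some genus $q$, and $K^2\le9$. Moreover
$h^0(\cO_{D_a})\le1+h^1(K)=1+q$.

Suppose $D_a$ contains a cycle of rational curves. The cycle cannot lie in a
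fibre of a ruling, so $q=0$ and $D_a$ is connected. Now suppose $D_a$ consists
of elliptic curves. These dominate the base of the ruling, so $q\le1$ and there
are at most two of them. If there are two, then $q=1$ and $C^2+C'^2=K^2\le0$.

(2) The exceptional curves of the map from $S_a$ to its image lie in the
exceptional divisor of $g$, hence in $D_a$. So $S_a$ is regular. The map is
crepant and all its exceptional curves have discrepancy $-1$, which gives the
claim.

(3) In the same way, over $\eta_i$ the scheme $\cZ$ is obtained from the
minimal resolution of \eqref{axis} by blowing up nodes of $\Theta$. This gives
the chain of $\bP^1$-fibrations, with adjacent ones meeting along sections.

By (2), the first section ends in a triple point. Follow $D_a$ from this point.
Every complete component reached has exactly two nodes, so we arrive at the
other section, which therefore also ends in a triple point. Any further
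connected component of $D_a$ would be a curve of arithmetic genus one inside a
fibre, which is impossible. Now proceed along the chain.
\end{proof}

Let $\Gamma$ be the dual complex of $\Theta$. Its vertices are the components,
its edges the double curves, and its triangles the triple points. It is
connected.

\begin{proposition}\label{elliptic}
A simple elliptic singularity which has a smoothing over some $R$ has degree
$e\le9$.
\end{proposition}

\begin{proof}
By Lemma~\ref{components} and the connectedness of $\Gamma$ there are no triple
points, and $\Gamma$ is a path. Number its vertices $0,\dots,r$, with $Z_0$ the
strict transform of $X$, and put $C_j=Z_{j-1}\cap Z_j$. The equation
$\divi t\cdot C_j=0$ reads
\[
(C_j^2)_{S_j}/m_j=-(C_j^2)_{S_{j-1}}/m_{j-1}.
\]
This number equals $e$ for $j=1$. By Lemma~\ref{components}(1) it is
nondecreasing in $j$, and it is at most $9$ for $j=r$.
\end{proof}

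\begin{proposition}\label{sphere}
If $X$ is a cusp then $\Gamma$ is a sphere. If $X=\bV_n$ then $\Gamma$ is a
disc, whose boundary edges are the non-complete double curves. In both cases
$(\tS_a,D_a)$ is a Looijenga pair for every complete component.
\end{proposition}

\begin{proof}
Every double curve on a non-complete component contains a triple point. By
Lemma~\ref{components}(1) and connectedness, the same holds on all components.
This gives the last assertion. It also shows that $\Gamma$ is a compact
surface, since the link of each vertex is a circle or an interval.

Let $\Gamma_0\subset\Gamma$ be the dual complex of
$\Theta^\circ=\Theta\setminus g^{-1}(0)$. For a cusp it is a point, and
$\Gamma$ is closed. For $\bV_n$ it is a circle, equal to $\partial\Gamma$. We
claim that
\[
H^1(\Gamma,\bZ/2)\to H^1(\Gamma_0,\bZ/2)
\]
is injective. The proposition follows, because in both cases this map is zero.

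A connected double cover of $\Gamma$ determines a connected \'etale double
cover of $\Theta$, by gluing copies of the $Z_a$. Since $\cZ$ is proper over
the $t$-adically complete ring $\cA$, this extends to an \'etale cover
$\cZ'\to\cZ$. The scheme $\cZ'$ is normal and connected. So
$\cA'=H^0(\cO_{\cZ'})$ is a complete local domain of dimension three, and
$\cZ'\to\Spec\cA'$ is proper with connected fibres.

By (F1) the punctured spectrum of $\cA'/t$ is connected, hence so is its
preimage in $\cZ'$. This preimage is the induced cover of $\Theta^\circ$. So
the original cover is nontrivial over $\Gamma_0$.
\end{proof}

\section{The necessary condition}\label{necessity}

We keep the notation of \S\ref{dlt}, with $X$ a cusp or $\bV_n$.

\begin{construction}\label{affine}
For a triangle $\tau$ of $\Gamma$ with vertices $a,b,l$, let $\tN_\tau$ be the
lattice with basis $e_a,e_b,e_l$. Let $m$ be the linear form on it with values
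$m_a,m_b,m_l$. Identify $\tau$ with the slice $m=1$ of the positive octant. Its
lattice of integral tangent vectors is $\ker m$.

Suppose $\tau'$, with vertices $a,b,l'$, is adjacent to $\tau$ along the
complete double curve $C\subset Z_a\cap Z_b$. Identify $\tN_{\tau'}$ with
$\tN_\tau$ by fixing $e_a$ and $e_b$ and imposing
\begin{equation}\label{glue}
e_l+e_{l'}+(Z_a\cdot C)\,e_a+(Z_b\cdot C)\,e_b=0 .
\end{equation}
The coefficients are integers by Lemma~\ref{structure}(3). The identification
respects $m$, because $\divi t\cdot C=0$. This defines an integral affine
structure on $\Gamma$ away from the vertices.

The form $m$ is primitive on any triangle with a vertex of multiplicity one.
Hence it is primitive on every triangle.
\end{construction}

Fix a vertex $a$. Modulo $e_a$, relation \eqref{glue} becomes the defining
relation of $B(S_a,D_a)$, by Lemma~\ref{structure}(3). So projection along
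$e_a$ identifies a neighbourhood of $a$ in $\Gamma$ with a neighbourhood of the
origin in $B(S_a,D_a)$. The lattices need not agree: the image of $\ker m$ in
$\tN_\tau/\bZ e_a$ is the sublattice
\begin{equation}\label{sublattice}
m\equiv0 \bmod m_a .
\end{equation}

Write $D_a=\sum D_j$, and let $m_j$ be the multiplicity of the other component
through $D_j$. By Lemma~\ref{structure}(1), the sheaf $\cO(Z_a)$ is invertible
outside finitely many points. So it induces a Weil divisor class on $S_a$,
which we extend to a line bundle $L$ on the minimal resolution $\tS_a$. Since
$\divi t$ is principal,
\begin{equation}\label{divisible}
m_aL+\sum m_jD_j+\sum b_lG_l\sim0
\end{equation}
for some integers $b_l$, where the $G_l$ are the exceptional curves of
$\tS_a\to S_a$.

\begin{proposition}\label{interior}
If $Z_a$ is complete, then $a$ is a Looijenga point of $\Gamma$.
\end{proposition}

\begin{proof}
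Apply Lemma~\ref{cover} to $(\tS_a,D_a)$, using \eqref{sublattice},
\eqref{divisible} and the primitivity of $m$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}, (2)$\Rightarrow$(3)]
Orient the sphere $\Gamma$, and let $a$ be the vertex of the strict transform
of $X$. Here $m_a=1$. By Lemma~\ref{components}(2), a neighbourhood of $a$ is
the affine cone of the exceptional cycle of $X$. Let $d'$ be the type of this
cycle, read counterclockwise. For a small counterclockwise loop $\gamma$ around
$a$ and the radial field $\xi$, we have $h(\gamma,\xi)=\Delta^{-4}\rho(d')$.

Let $P$ be the disc bounded by $\gamma$ which does not contain $a$. Its
oriented boundary is $\gamma^{-1}$. By Propositions~\ref{interior}
and~\ref{disc}, the braid
\[
\Delta^4h(\gamma,\xi)^{-1}=\Delta^8\rho(d')^{-1}
\]
is quasipositive. By Lemma~\ref{dual} and Proposition~\ref{qp}, the dual type
is anticanonical.
\end{proof}

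\section{The sufficient condition}\label{sufficiency}

Call a singularity \emph{good} if it is one of the following: a rational double
point, a simple elliptic singularity of degree at most $9$, or a cusp with
anticanonical dual type.

Good singularities over $\bC$ are smoothable. In the simple elliptic case this
is due to Pinkham \cite{P74}. For cusps it is \cite[Theorem~0.5]{GHKI} or
\cite{E18}. The same then holds over every algebraically closed field of
characteristic zero. Indeed, an isolated singularity is defined over a
countable subfield, and smoothability can be read off from its algebraic versal
family, which commutes with field extension. So from now on we assume
$\operatorname{char}k=p>0$.

We recall algebraization and openness of versality for isolated singularities
\cite{El74}, \cite[\S4]{Ar74}.

\begin{theorem}[Elkik, Artin]\label{versal}
Let $X$ be a normal singularity over $k$. There are a Noetherian henselian
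local $W(k)$-scheme $V$ with residue field $k$, and a flat affine family
$\cU\to V$ of finite type, with the following properties.
\begin{enumerate}
\item The non-smooth locus is finite over $V$. The closed fibre has just one
singular point, and its completion there is $X$.
\item Let $\Spec\kappa\to V$ be a geometric point, and $R'$ a complete discrete
valuation ring over $W(k)$ with residue field $\kappa$. Any collection of
deformations over $R'$ of the singularities of $\cU_\kappa$ is induced by a
$W(k)$-morphism $\Spec R'\to V$ extending the given point.
\end{enumerate}
\end{theorem}

Fix such a family for a cusp or simple elliptic singularity $X$. Let $V^\circ$
be the open set of points with smooth fibre. Call a point of $V$ \emph{good} if
all singularities of its geometric fibre are good. We will use that any
specialization in $V$ is realized by a complete discrete valuation ring with
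algebraically closed residue field.

\begin{lemma}\label{closuregood}
Every point $y$ of $\overline{V^\circ}$ is good.
\end{lemma}

\begin{proof}
All geometric fibres are normal and Gorenstein, because the closed fibre is. We
claim they are log canonical. Realize the specialization from $y$ to the closed
point by a valuation ring $R'$. After a finite extension of $R'$, a log
resolution of the geometric generic fibre and all its exceptional curves are
defined over the fraction field. The generic fibre is log canonical by
Lemma~\ref{lc}, and the claim follows.

Now realize a specialization from a point of $V^\circ$ to $y$. This gives a
smoothing of each singularity of the geometric fibre at $y$. Apply
Proposition~\ref{elliptic} and the implication (2)$\Rightarrow$(3) of
Theorem~\ref{main}.
\end{proof}

\begin{lemma}\label{liftsing}
Let $X_1$ be a good singularity over an algebraically closed field $\kappa$ of
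characteristic $p$. It has a deformation over $W(\kappa)$ whose geometric
generic fibre is singular, with only smoothable singularities.
\end{lemma}

\begin{proof}
If $X_1$ is a rational double point, lift its equation to a power series
without constant or linear terms. The generic fibre is singular, and its
singularities are isolated hypersurface singularities.

Otherwise, represent $X_1$ by an affine surface with one singular point. Let
$\tX$ be its minimal resolution, with exceptional curve $E$. We have
$H^2(\tX,T_{\tX}(-\log E))=0$, since the fibres of the resolution have
dimension at most one. So the normal crossing pair $(\tX,E)$ lifts to a formal
scheme over $W(\kappa)$, with a relative normal crossing divisor $\cE$.

The bundle $\cO(-E)$ is numerically equivalent to $K_{\tX}$, so its $H^1$
vanishes \cite[10.4]{K13}. Hence functions vanishing on $E$ lift, and so do
constants. The ring $\cA$ of functions on the formal scheme is therefore a flat
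lift of the coordinate ring of the surface.

A suitable negative combination of the components of $\cE$ is ample. So the
formal scheme algebraizes to a projective birational morphism onto $\Spec\cA$,
whose exceptional locus is $\cE$. The geometric generic fibre of $\Spec\cA$
thus has exactly one singular point. It is simple elliptic of the same degree
as $X_1$, or a cusp of the same type. It is good and of characteristic zero,
hence smoothable.
\end{proof}

\begin{proposition}\label{induction}
Every good point $y\in V$ of characteristic $p$ is a specialization of a point
of $V^\circ$ of characteristic $p$.
\end{proposition}

\begin{proof}
We use induction on $\dim\cO_{V,y}$. We may assume $y\notin V^\circ$.

Apply Lemma~\ref{liftsing} to each singularity of the geometric fibre at $y$,
and then Theorem~\ref{versal}(2). We obtain a point $y_1$ of characteristic
zero which specializes to $y$. Its geometric fibre is singular, with smoothable
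singularities. By Theorem~\ref{versal}(2) again, $y_1$ is a specialization of a
point $y_2\in V^\circ$.

The points $y_2,y_1,y$ are distinct. So the local ring at $y$ of the closure of
$y_2$ is a domain of dimension at least two, in which $p$ is a nonzero nonunit.
A minimal prime over $p$ has height one, so it is not the maximal ideal. It
defines a point $y'\ne y$ of characteristic $p$ which specializes to $y$.

This point lies in $\overline{V^\circ}$, so it is good by
Lemma~\ref{closuregood}. Since $\dim\cO_{V,y'}<\dim\cO_{V,y}$, the induction
hypothesis applies to $y'$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{main} and~\ref{reduction}]
In Theorem~\ref{main}, the implication (1)$\Rightarrow$(2) is trivial, and
(2)$\Rightarrow$(3) was proved in \S\ref{necessity}. Assume (3). The case of
characteristic zero was recalled above.

In characteristic $p$ the closed point of $V$ is good. By
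Proposition~\ref{induction}, the reduction of $V$ modulo $p$ meets $V^\circ$.
Choose an integral curve in this reduction which meets $V^\circ$. Normalizing
and completing it gives a smoothing over $k[[t]]$.

For Theorem~\ref{reduction}, let $y$ be a generic point of the reduction of
$\overline{V^\circ}$. It is good by Lemma~\ref{closuregood}. So it lies in
$V^\circ$ by Proposition~\ref{induction}.
\end{proof}

\section{Smoothings of the vertex}

Let $\cX$ be a smoothing of $\bV_n$ of type $d$, with all $c_i\ge2$, and let
$\Gamma$ be the disc of \S\ref{necessity}. We enlarge $\Gamma$ by a collar
whose boundary records $d$.

\begin{construction}\label{collar}
Fix an axis $i$. Let $u,v,w$ be as in \eqref{axis}, and let $x$ be a lift of
$x_i$. Let $C$ be a double curve over this axis, ending at the triple point $Q$
with triangle $\tau$. Choose local equations $y_1,y_2,y_3$ at $Q$ for the three
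components, with $C=\{y_1=y_2=0\}$.

Suppose $f$ is a rational function whose divisor near the generic point of $C$
is supported on $\Theta$. Write $f=y_1^\alpha y_2^\beta f_0$ with $f_0$ a unit
at that generic point. Let $\bar f$ be the linear form
$(\alpha,\beta,\ord_Q(f_0|_C))$ on $\tN_\tau$. Then $\bar t=m$, and since $C$
maps birationally to the axis, $\bar x=(0,0,1)$ and $\bar w=d_i\bar x$. Hence
\begin{equation}\label{side}
\bar u+\bar v=c_i\,m+d_i\,\bar x .
\end{equation}

Over $\eta_i$ the scheme $\cZ$ is a toric resolution of \eqref{axis}. So
$(\bar u,\bar x,m)$ is a basis of the dual of $\tN_\tau$. Thus
$(\bar u,\bar x)$ are integral affine coordinates on $\tau$, with $\bar x\ge0$.
They map the boundary edges over the $i$th axis consecutively onto the segment
$0\le\bar u\le c_i$, $\bar x=0$. Along this segment, attach a thin strip
$-\epsilon\le\bar x\le0$.

By Lemma~\ref{components}(2), a neighbourhood of the vertex of $\Pi_{i,i+1}$ is
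a standard quadrant. Its coordinates are the tropicalizations of $x_i$ and
$x_{i+1}$. In terms of the $i$th axis they are $\bar x$ and $\bar v$, and in
terms of the next axis they are $\bar u$ and $\bar x$. Join the two strips
there by extending both coordinates down to $-\epsilon$.

The result is a disc $P$. The vertices of the planes are nonsingular interior
points of $P$, and $\partial P$ is a polygon with $n$ sides and standard convex
corners. By \eqref{side}, its primitive inward conormals satisfy
$\nu_{i-1}+\nu_{i+1}=d_i\nu_i$.
\end{construction}

\begin{lemma}\label{axispoint}
If $Z_a$ lies over an axis, then $a$ is a Looijenga point of $P$.
\end{lemma}

\begin{proof}
Put $z=u^{m_a}/t^{\ord_{Z_a}u}$. This is a coordinate on the generic fibre of
$S_a\to\Spec k[[x]]$. Its zero and pole are the two sections $C,C'$ in $D_a$.
The forms $(\bar x,\bar z)$ give coordinates on $\tN_\tau/\bZ e_a$, for the
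triangles $\tau$ at either section.

Blowing up a node of $D_a$ on $\tS_a$ only subdivides a cone, and
\eqref{divisible} pulls back. So we may assume that $D_a$ contains a component
of the closed fibre. By adjunction, a fibre component outside $D_a$ is then
either a $(-2)$-curve disjoint from $D_a$, or a $(-1)$-curve meeting $D_a$
once. The fibre is connected, so if there are such components, one of them is a
$(-1)$-curve. It meets a complete component of $D_a$, since the sections meet
the fibre only at nodes.

Contract it and repeat. We reach a surface whose closed fibre is a chain
contained in the boundary. This surface is toric, with coordinates $(x,z)$. Its
fan fills the half-plane $\bar x\ge0$. Complete the fan by the ray through
$(-1,0)$, and perform the same interior blowups on the resulting complete toric
surface over $k$. We get a Looijenga pair $(Y,D)$, fibred over $\bP^1$, whose
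base change to $k[[x]]$ is $\tS_a$. Its boundary consists of $D_a$ and the
fibre $D_\infty$ at infinity.

By Construction~\ref{collar}, a neighbourhood of $a$ in $P$ is a neighbourhood
of the origin in $B(Y,D)$, with the sublattice \eqref{sublattice}. The strip
supplies the two cones adjacent to the ray of $D_\infty$. On the strip we use
the lattice $\tN$ with coordinates $(\bar u,\bar x,m)$. Let $e_\infty\in\tN$
lift the generator of that ray, and put $m_\infty=m(e_\infty)$.

It remains to check the divisibility hypothesis of Lemma~\ref{cover}. The
kernel of the surjection $\Pic Y\to\Pic\tS_a$ is generated by $D_\infty$. So
\eqref{divisible} gives an integer $s$ with
\[
\sum m_jD_j+m_\infty D_\infty+\sum b_lG_l\equiv sD_\infty \mod m_a\Pic Y .
\]
Intersect both sides with the section $C$. The right side gives $s$. The left
side gives $m(e+e_\infty+(C^2)e_C)$, where $e_C$ corresponds to $C$ and $e$ to
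the complete component of $D_a$ meeting $C$. The vector $e+e_\infty+(C^2)e_C$
lies in $\bZ e_a$, by the defining relation of $B(Y,D)$. Hence $m_a$ divides
$s$, and Lemma~\ref{cover} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{vertex}]
By Proposition~\ref{interior} and Lemma~\ref{axispoint}, all singular points of
$P$ are Looijenga points. Orient $P$ so that its sides are numbered
counterclockwise. The primitive tangent vectors to the sides satisfy the same
relations as the conormals, and they turn counterclockwise at each corner.

Round the corners, and let $\xi$ be the tangent field of $\partial P$. By
property (c) of \S\ref{braids}, $\Delta^4h(\partial P,\xi)=\rho(d)$. This braid
is quasipositive by Proposition~\ref{disc}. So $d$ is anticanonical by
Proposition~\ref{qp}.

Conversely, suppose $\operatorname{char}k=0$, and let $(Y,D)$ be a Looijenga
pair of type $d$. By \cite[Theorem~0.1]{GHKI}, the mirror family of $(Y,D)$ is
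a formal smoothing of $\bV_n$. Its base is the spectrum of a completed monoid
ring, with monomials $z^\beta$ indexed by curve classes $\beta$. By its
construction in \cite[\S2]{GHKI}, the family is given along the $i$th axis by
\[
X_{i-1}X_{i+1}=z^{[D_i]}X_i^{-D_i^2}f_i ,
\]
where $X_j$ reduces to $x_j$ and $f_i$ reduces to $1$ on the central fibre.

There is a nonzero function on the base which annihilates the singular locus of
the family. Choose an arc through the closed point on which this function and
all the $z^{[D_i]}$ are nonzero. Restrict the family to the arc and complete at
the origin. The result is a smoothing of $\bV_n$ over $k[[t]]$ of type $d$.
\end{proof}

\end{document}
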